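\documentclass[12pt,reqno,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Ma\~n\'e's conjecture in the $C^3$ topology]{Ma\~n\'e's conjecture in the $C^3$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Ma\~n\'e's conjecture in the $C^3$ topology on closed manifolds of every dimension. For any Tonelli Hamiltonian of class $C^4$, there is an open and dense set of $C^3$ potentials for which the Aubry set is a single hyperbolic periodic orbit or a hyperbolic equilibrium. The perturbation comes from a variational problem: we subtract from the action a small multiple of an explicit convex functional of the measure, and show that every minimizer is carried by a closed orbit. As consequences, smooth critical subsolutions exist for a $C^3$-dense set of smooth potentials, and the known criteria for Lyapunov stability in contact-type Hamilton--Jacobi equations reduce, for these potentials, to the sign of one integral along one hyperbolic orbit.
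\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the critical Hamilton--Jacobi equation
\begin{equation}\label{HJ}\tag{HJ}
H(x,Du(x))-V(x)=c(V)\quad\text{for }x\in M.
\end{equation}
Here $M$ is a closed connected smooth manifold of dimension $n$, $V$ is a potential, and $c(V)$ is the only constant for which viscosity solutions exist. Our standing assumption is the following.
\begin{itemize}
\item[(H)] $H:T^*M\to\R$ is of class $C^4$ and superlinear in $p$, and $\partial^2_pH$ is positive definite.
\end{itemize}
Let $L$ be the Legendre transform of $H$, so that the Lagrangian of \eqref{HJ} is $L+V$.

Many asymptotic problems for Hamilton--Jacobi equations are decided on the Aubry set of \eqref{HJ} and by the Mather measures it carries. A recent example is the Lyapunov stability of stationary solutions of contact-type equations. The criteria of Ruan, Wang and Yan \cite{RWY} and of Ni and Yan \cite{NY} are sign conditions on integrals against Mather measures. In general these measures can be as complicated as the invariant measures of an arbitrary vector field. Ma\~n\'e \cite{Ma1,Ma2} conjectured that, for a generic potential, they are as simple as possible.

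\begin{defn}
A closed orbit is a periodic orbit or an equilibrium of the Euler--Lagrange flow. Hyperbolicity of a periodic orbit is understood within its energy level. Ma\~n\'e's conjecture holds in the $C^m$ topology if, for an open and dense set of $V\in C^m(M)$, the Aubry set of $L+V$ is a single hyperbolic closed orbit.
\end{defn}

The earlier results concern the $C^2$ topology. Figalli and Rifford \cite{FR} closed Aubry sets by $C^2$-small potentials, under a regularity assumption on a critical solution or subsolution. Contreras, Figalli and Rifford \cite{CFR} proved that Aubry sets on surfaces are $C^2$-generically hyperbolic. Contreras \cite{Co} closed hyperbolic Ma\~n\'e sets by $C^2$-small potentials, which gives the $C^2$ conjecture on surfaces. The recent preprints \cite{P1,P2} treat the $C^2$ topology for flows and for twist maps. Beyond $C^2$ the nature of the problem changes. A $C^2$-small potential perturbs the Hamiltonian vector field in $C^1$, the regularity of Pugh's closing lemma, while a $C^3$-small potential perturbs it in $C^2$. In variational terms, closing a return of size $r$ costs an action of order $r^2$, and a $C^3$-small well of width $r$ has depth only $o(r^3)$.

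\begin{thm}\label{thm1}
Assume {\rm (H)}. The set of $V\in C^3(M)$ for which the Aubry set of $L+V$ is a single hyperbolic closed orbit is open and dense in $C^3(M)$.
\end{thm}

There is no restriction on the dimension, on the dynamics of the unperturbed Aubry set, or on the regularity of solutions. A prescribed cohomology class can be absorbed into $L$. We make no claim about the $C^m$ topology for $m\geq4$.

We do not select an orbit and then close it. In Section \ref{Sec3} we define a convex, weakly continuous functional $\Psi$ on the probability measures on $M$. It depends only on an embedding of $M$ in a Euclidean space. For $\ep>0$ we consider the problem
\begin{equation}\label{P}\tag{P$_\ep$}
\text{minimize }\int_{TM}L\,d\tilde\mu-\ep\Psi(\mu)\text{ over all closed measures }\tilde\mu,
\end{equation}
where $\mu$ denotes the projection of $\tilde\mu$ to $M$.

\begin{prop}\label{pen}
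Assume {\rm (H)}. Problem \eqref{P} has a minimizer. For each minimizer $\tilde\nu$ there is $V\in C^3(M)$ with $\|V\|_{C^3}\leq C\ep$ such that $\tilde\nu$ is the only Mather measure of $L+V$. The constant $C$ depends only on the embedding of $M$.
\end{prop}

\begin{thm}\label{thm2}
Assume {\rm (H)}. For every $\ep>0$, every minimizer of \eqref{P} is carried by a closed orbit.
\end{thm}

The functional $\Psi$ has two parts. The first is a sum of entropies at all scales. It forces every closed curve of small action to be distributed like $\nu$. The second is a sum of normalized interaction energies. It makes the second variation of the action coercive wherever $\nu$ has dimension less than one across the flow. If the minimizer is not periodic, an estimate for the Green bundles first pushes this dimension below one. The second part then gives uniform hyperbolicity, and a count of pseudo-orbits leads to a contradiction.

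Several ideas have precedents. Using convexity to select a minimizing measure goes back to \cite{Ma1}. The interaction term was suggested by the results of \cite{BCLR,CFP} on the discreteness of minimizers of mildly repulsive energies. The relation between the second variation, Green bundles and hyperbolicity is classical; see \cite{AMB,CI,Ar}. Lemma \ref{trace} is analogous to Wegner's estimate \cite{We}. Shortest periodic pseudo-orbits were used in ergodic optimization by Bressaud and Quas \cite{BQ}, and for Lagrangians in \cite{Co}.

We finally return to the Hamilton--Jacobi equation.

\begin{cor}\label{cor}
Assume {\rm (H)} with $H\in C^\infty$. For $V$ in a $C^3$-open and $C^3$-dense subset of $C^\infty(M)$, the Aubry set is one hyperbolic closed orbit $(x(t),\dot x(t))$, $0\leq t\leq T$, and the following hold.
\begin{itemize}
\item[(1)] Equation \eqref{HJ} has a $C^\infty$ subsolution.
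\item[(2)] Let $u_-$ be a solution of \eqref{HJ}. Let $W(x,u)$ and $\partial_uW(x,u)$ be continuous, with $\partial_uW$ bounded and $W(x,u_-(x))=0$. As a stationary solution of
\[u_t+H(x,Du)-V(x)+W(x,u)=c(V),\]
$u_-$ is locally asymptotically stable, at an exponential rate, if $\int_0^T\partial_uW(x(t),u_-(x(t)))\,dt>0$. It is Lyapunov unstable if this integral is negative.
\end{itemize}
\end{cor}

\subsection*{Notation}
We embed $M$ in $\R^N$ with $N\geq n+10$ and use Euclidean distances. The nearest point projection onto $M$ is $\Pi$. The open $r$-neighborhood of a point or set $S$ is $B(S,r)$. We write $\mu(f)=\int f\,d\mu$. An \emph{$r$-bump over $S$} is a smooth $f:\R^N\to[0,1]$ equal to $1$ on $S$ and to $0$ outside $B(S,r)$, with $\|D^2f\|_\infty\leq Cr^{-2}$. We fix
\[k=3.001,\qquad\kappa=3.002.\]
None of the numerical exponents below is optimized. Positive constants $c,C$ may change from line to line. Unless stated otherwise they may depend on $M,L,\ep,\tilde\nu$, but not on points or scales.

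\subsection*{Organization}
Section \ref{Sec2} contains background from weak KAM theory and the second variation of the action. In Section \ref{Sec3} we construct $\Psi$, prove Proposition \ref{pen} and estimate the resulting potential. Theorem \ref{thm2} is proved in Section \ref{Sec4}. Theorem \ref{thm1} and Corollary \ref{cor} are deduced in Section \ref{Sec5}.

\section{Preliminaries}\label{Sec2}

A probability measure $\tilde\mu$ on $TM$ with finite first moment is \emph{closed} if $\int Df(x)v\,d\tilde\mu=0$ for all $f\in C^1(M)$.

\begin{prop}\label{wkam}\cite{Mat,Ma1,Ma2,FS,Be1,CIb,CP}.
Let $V\in C^3(M)$.
\begin{itemize}
\item[(1)] The minimum of $\int(L+V)\,d\tilde\mu$ over closed measures is $-c(V)$. The minimizers, called Mather measures, are the invariant probability measures carried by the Aubry set. This set is a compact invariant Lipschitz graph over its projection, contained in the energy level $c(V)$.
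\item[(2)] Equation \eqref{HJ} has a subsolution $u\in C^{1,1}(M)$. For any such $u$, at each point $(x,v)$ of the Aubry set, $Du(x)=\partial_vL(x,v)$ and equality holds in \eqref{HJ}.
\item[(3)] The Ma\~n\'e set contains the Aubry set and depends upper semicontinuously on $V$. The two sets coincide if the Mather measure is unique.
\end{itemize}
\end{prop}

We also use Lyapunov norms in the following standard form.

\begin{prop}\label{lyap}\cite{BP}.
Let $F$ be the time-one map of a $C^2$ flow with a compactly supported ergodic invariant probability measure. There is $\lambda>0$ with the following property. For every $\omega>0$ and almost every $z$, there are an invariant splitting $E^u\oplus E^{cs}$ along the orbit $(F^iz)_{i\geq0}$ and norms $\|v\|=\max\{\|v^u\|,\|v^{cs}\|\}$ such that
\[|v|\leq\|v\|\leq C(z,\omega)e^{\omega i}|v|\quad\text{at }F^iz,\]
\[\|DFv^u\|\geq e^\lambda\|v^u\|,\qquad\|DFv^{cs}\|\leq e^\omega\|v^{cs}\|.\]
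\end{prop}

For the rest of this section fix $V\in C^3(M)$, a Mather measure $\tilde\nu$ and a $C^{1,1}$ subsolution $u$. Put $\sL=L+V+c(V)$ and $\cM=\operatorname{supp}\nu$. The support of $\tilde\nu$ is the graph of a Lipschitz vector field $X$ on $\cM$. We denote its flow by $\phi_t$ and write $x_t=\phi_tx$. For a closed measure $\tilde\mu$ and a curve $\gamma:[a,b]\to M$, set
\[\A(\tilde\mu)=\int\sL\,d\tilde\mu,\qquad\A(\gamma)=\int_a^b\sL(\gamma,\dot\gamma)\,dt-u(\gamma(b))+u(\gamma(a)).\]
Both are nonnegative, and $\A$ vanishes on orbit arcs in $\cM$. A \emph{loop} is a closed curve $P$ of speed at most $1+\max|X|$. If its period is $T$, its time average is a closed measure $\tilde\mu_P$ with $\A(\tilde\mu_P)=\A(P)/T$.

If $\phi$ has no fixed or periodic point, compactness gives
\begin{equation}\label{aper}
|x_t-x|\geq c|t|\quad\text{for }x\in\cM,\ |t|\leq10.
\end{equation}

\begin{lem}\label{basic}
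\begin{itemize}
\item[(1)] Let $y\in\cM$, let $z\in M$ be close to $y$, and let $h\in[\frac12,1]$. There is a curve from $z$ to $y_h$, of duration $h$ and action at most $C|z-y|^2$, which is $C|z-y|$-close in $C^1$ to the orbit of $y$. There is a similar curve from $y_{-h}$ to $z$.
\item[(2)] Assume \eqref{aper}. If $Y\subset\cM$ lies in a ball of small radius $r$ and $\nu(Y)>0$, then there are $x\in Y$ and $T\in[2,Cr/\nu(Y)]$ with $x_T\in Y$.
\end{itemize}
\end{lem}
\begin{proof}
For (1), take $t\mapsto\Pi(y_t+(1-t/h)(z-y))$. Its action is a nonnegative $C^{1,1}$ function of $z$ which vanishes at $y$. For (2), by \eqref{aper} we can choose $c/r$ disjoint sets $\phi_tY$ with $t\in[0,1]$. Their union $Z$ has measure at least $c\nu(Y)/r$. The sets $\phi_{3j}Z$ with $0\leq j\leq1/\nu(Z)$ cannot be disjoint.
\end{proof}

\subsection*{The second variation}
Assume that $X$ does not vanish. Let $E_x$ be the orthogonal complement of $X(x)$ in $T_xM$. Along an orbit we identify the spaces $E_{x_t}$ by a parallel orthonormal frame. A \emph{field} is a section $\eta(t)\in E_{x_t}$ of class $H^1_{\rm loc}$, and $\dot\eta$ is its derivative in this frame.

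If the curve $y(t)=\Pi(x_t+\eta(t))$ is run with time element $(1+b(t))\,dt$, its action density is
\[F(t,\eta,\dot\eta,b)=(1+b)\,\sL\Big(y,\frac{\dot y}{1+b}\Big).\]
This function is $C^3$ in $(\eta,\dot\eta,b)$ near $0$, with uniform bounds. At $0$ we have $\partial_bF=0$, since the energy of $\sL$ vanishes, and $\partial_b^2F>0$. Hence $F$ has a local minimum in $b$ at $b=b_1(\eta,\dot\eta)+O(|\eta|^2+|\dot\eta|^2)$, with $b_1$ linear. Let $\gamma_\eta$ be the curve run with this optimal $b$. The minimum value is a $C^3$ function of $(\eta,\dot\eta)$. We write its Hessian at $0$ as
\[q(\eta)=\sA\dot\eta\cdot\dot\eta+2\sB\eta\cdot\dot\eta+\mathsf C\eta\cdot\eta,\qquad Q(\eta)=\int q(\eta)\,dt.\]
The coefficients are continuous functions of $x_t$, and $\sA$ is positive definite. By the Euler--Lagrange equation, the terms of order zero and one add up to $\frac d{dt}[u(x_t)+Du(x_t)\eta]$. Set
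\[U(x,v)=u(\Pi(x+v))-u(x)-Du(x)v=O(|v|^2).\]
For a field on $[t_1,t_2]$ with $|\eta|+|\dot\eta|$ small, we obtain
\begin{equation}\label{taylor}
\A(\gamma_\eta)=\frac12\int_{t_1}^{t_2}q(\eta)\,dt-\big[U(x_t,\eta(t))\big]_{t_1}^{t_2}+O\Big(\int_{t_1}^{t_2}(|\eta|+|\dot\eta|)^3dt\Big).
\end{equation}

In particular $Q\geq0$ on compactly supported fields, so the Jacobi equation of $Q$ has no conjugate points. For $\tau>0$ define symmetric operators $S^\tau_\pm(x)$ on $E_x$ by
\[S^\tau_+v\cdot v=\min\int_{-\tau}^0q(\eta)\,dt,\qquad-S^\tau_-v\cdot v=\min\int_0^\tau q(\eta)\,dt,\]
where $\eta(0)=v$ and $\eta(\pm\tau)=0$. As $\tau$ increases, $S^\tau_+$ decreases and $S^\tau_-$ increases, and always $S^\tau_+>S^{\tau'}_-$. So these operators are uniformly bounded for $\tau\geq1$, and they have limits $S_\pm$, which represent the Green bundles. Put
\[g_\tau=S^\tau_+-S^\tau_->0,\qquad g=S_+-S_-\geq0.\]
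The functions $S_\pm(x_t)$, $S^t_+(x_t)$ and $S^{\tau-t}_-(x_t)$ of $t$ solve the Riccati equation of $Q$. For solutions $S,S'$ of this equation, put $Z=\sA^{-1}(S-\sB)$ and $Z'=\sA^{-1}(S'-\sB)$. We use the two classical identities
\begin{gather}
q(\eta)-\frac d{dt}(S\eta\cdot\eta)=\sA(\dot\eta-Z\eta)\cdot(\dot\eta-Z\eta),\label{square}\\
\frac d{dt}\log\det(S-S')=-\tr Z-\tr Z'\quad\text{if }S>S'.\label{det}
\end{gather}

Finally, if $y\in\cM$ is close to $x$, we write
\[y_{\sigma(t)}=\Pi(x_t+\xi(t)),\qquad\sigma(0)\text{ small},\]
for as long as the field $\xi$ stays small. We call $\xi$ the \emph{displacement} of $y$ from $x$. If $|y_t-x_t|\leq\rho$ on an interval containing $0$ and $\rho$ is small, then $|\xi(t)|+|\sigma(t)-t|\leq C\rho$ there. Since $X$ is Lipschitz, $|\dot\xi|\leq C|\xi|$. The orbit of $y$ has zero energy and zero action, so it is $\gamma_\xi$, and \eqref{taylor} gives
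\begin{equation}\label{dU}
\frac d{dt}U(x_t,\xi)=\frac12q(\xi)+O(|\xi|^3).
\end{equation}
Let $\chi$ be a compactly supported function with $|\chi|,|\dot\chi|\leq1$. Testing the Euler--Lagrange equation of $\xi$ against $\chi^2\xi$, and using $q(\chi\xi)=q(\xi,\chi^2\xi)+\dot\chi^2\sA\xi\cdot\xi$, we get
\begin{equation}\label{cacc}
Q(\chi\xi)\leq C\int_{\operatorname{supp}\chi}\big(\dot\chi^2|\xi|^2+|\xi|^3\big)\,dt.
\end{equation}

\section{Proof of Proposition \ref{pen}}\label{Sec3}

We first define $\Psi$. Let $\varphi$ be a smooth radial probability density supported in the unit ball of $\R^N$. Put $\varphi_i=2^{iN}\varphi(2^i\cdot)$, $\mu_i=\varphi_i*\mu$ and
\[\mathcal H_i(\mu)=\int_{\R^N}(1+\mu_i)\log(1+\mu_i)\,dz\in[0,Ci].\]
Let $K\geq100$ be a constant depending only on $N$, to be fixed in \eqref{K}. Put
\[G(y)=\int_0^1t^{k-2}\exp\Big(-\frac{|y|^2+K^{-2}}{t^2}\Big)\frac{dt}t.\]
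This kernel is smooth and positive definite, and $0<G\leq1$. Fix a smooth $\psi:\R^N\to[0,1]$ equal to $1$ on $B(0,N)$ and supported in $B(0,2N)$. For $R=R_j=K^{-j}$ and $z\in R\Z^N$, let $\psi_z=\psi((\cdot-z)/R)$, $\hat\psi_z=\psi((\cdot-z)/12R)$ and
\[I_z(\mu)=\iint\psi_z(x)\psi_z(y)G\Big(\frac{x-y}R\Big)d\mu(x)\,d\mu(y),\qquad\mathcal E_j(\mu)=\sum_{z\in R\Z^N}\frac{I_z(\mu)}{\mu(\hat\psi_z)}.\]
Terms with zero denominator are set to zero. Each term is at most $\mu(\psi_z)$, so $\mathcal E_j$ is continuous and bounded uniformly in $j$. We define
\[\Psi=\sum_{j\geq1}R_j^k\,\mathcal E_j+\sum_{i\geq1}i^{-3}2^{-ik}\,\mathcal H_i.\]

\medskip

\noindent{\bf Proof of Proposition \ref{pen}.} The functional $\Psi$ is bounded and weakly continuous. By superlinearity, the closed measures with $\int L\,d\tilde\mu\leq C$ form a weakly compact set, on which the action is lower semicontinuous. So minimizers exist. Let $\tilde\nu$ be one of them. If $m_z:=\nu(\hat\psi_z)>0$, set
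\[w_z(x)=\frac{2\psi_z(x)}{m_z}\int\psi_z(y)G\Big(\frac{x-y}R\Big)d\nu(y),\qquad\hat w_z=\frac{I_z(\nu)}{m_z^2}\hat\psi_z.\]
Otherwise set $w_z=\hat w_z=0$. Expanding $I_z(\mu-m_z^{-1}\mu(\hat\psi_z)\nu)\geq0$ gives
\[\frac{I_z(\mu)}{\mu(\hat\psi_z)}\geq\mu(w_z-\hat w_z),\]
with equality for $\mu=\nu$. This also shows that $\mathcal E_j$ is convex. Define on $\R^N$
\[V_j=R_j^k\sum_{z\in R_j\Z^N}(w_z-\hat w_z),\qquad v_i=i^{-3}2^{-ik}\varphi_i*\log(1+\nu_i),\]
\[V=-\ep\Big(\sum_jV_j+\sum_iv_i\Big).\]
For $l\leq4$, with constants depending only on $N$ and $K$,
\begin{equation}\label{der}
\|D^lV_j\|_\infty\leq CR_j^{k-l},\qquad\|D^lv_i\|_\infty\leq Ci^{-2}2^{i(l-k)}.
\end{equation}
Since $k>3$, this gives $\|V\|_{C^3}\leq C\ep$. The second derivative of $(1+s)\log(1+s)$ is $1/(1+s)$. Hence the minimality of $\tilde\nu$ implies, for every closed $\tilde\mu$,
\begin{equation}\label{stab}
\int(L+V)\,d(\tilde\mu-\tilde\nu)\geq\frac\ep2\sum_{i\geq1}i^{-3}2^{-ik}\int\frac{(\mu_i-\nu_i)^2}{1+\mu_i+\nu_i}\,dz.
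\end{equation}
So $\tilde\nu$ is a Mather measure of $L+V$, and every Mather measure projects to $\nu$. Uniqueness follows from the graph property.\qed

\medskip

From now on we use the notation of Section \ref{Sec2} for this $V$ and $\tilde\nu$. The left side of \eqref{stab} is $\A(\tilde\mu)$.

\begin{lem}\label{equi}
Let $\tilde\mu$ be closed and $0<r\leq\frac12$. For every Borel set $S\subset M$,
\begin{equation}\label{S1}
\nu(S)\leq C\big(\mu(B(S,2r))+r^{-\kappa}\A(\tilde\mu)+r^{10}\big),
\end{equation}
and the same bound holds for $\mu(S)$ with $\nu(B(S,2r))$ on the right. For every $f\in C^2(\R^N)$,
\begin{equation}\label{S2}
|\mu(f)-\nu(f)|\leq Cr^{-\kappa/2}\big(\|f\|_\infty+r^2\|D^2f\|_\infty\big)\A(\tilde\mu)^{1/2}.
\end{equation}
\end{lem}
\begin{proof}
Choose $i$ with $r/2<2^{-i}\leq r$. Let $m$ and $m'$ be the integrals of $\nu_i$ and $\mu_i$ over $B(S,r)$, a set of volume at most $Cr^{10}$. Then $\nu(S)\leq m\leq\nu(B(S,2r))$, and likewise for $\mu$ and $m'$. By \eqref{stab} and the Cauchy--Schwarz inequality,
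\[(m-m')^2\leq Cr^{-\kappa}\A(\tilde\mu)(r^{10}+m+m').\]
This proves both forms of \eqref{S1}.

In the same way, $\|\mu_i-\nu_i\|_{L^1}\leq C2^{i\kappa/2}\A(\tilde\mu)^{1/2}$ for all $i$. Take a Littlewood--Paley decomposition of $f$ whose $i$-th piece has frequencies of size at most $2^i$. The Fourier transform of $\varphi_i$ is at least $\cos1$ at these frequencies. Dividing by it, we get $f=\sum_{i\geq1}\varphi_i*f_i$ with $\|f_i\|_\infty\leq C\|f\|_\infty$, and $\|f_i\|_\infty\leq C4^{-i}\|D^2f\|_\infty$ for $i\geq2$. Since $\kappa<4$, summing over $i$ gives \eqref{S2}.
\end{proof}

We turn to the effect of the interaction energies. For a function $f$ of one variable, put
\[\Delta_sf=f(s)+f(-s)-2f(0)-s^2f''(0),\qquad\cD f=\int_0^\infty\Delta_sf\,\frac{ds}{s^{1+k}}.\]
For $f$ on $\R^N$, we write $\Delta_sf(x,e)$ and $\cD f(x,e)$ for these expressions applied to $s\mapsto f(x+se)$. We have
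\begin{equation}\label{Delta}
|\Delta_sf|\leq C\min\{s^2\|f''\|_\infty,\ s^4\|f^{(4)}\|_\infty\}.
\end{equation}
In particular, $|\cD f|\leq C(t^{2-k}\|f''\|_\infty+t^{4-k}\|f^{(4)}\|_\infty)$ for every $t>0$.

\begin{lem}\label{student}
Let $a\in\R$, $b>0$ and $f_t(s)=\exp(-((s-a)^2+b^2)/t^2)$. There is $c>0$, depending only on $k$, such that
\[\int_0^\infty t^{k-1}\cD f_t\,\frac{dt}t=\frac{c\,b^k}{(a^2+b^2)^{(k+1)/2}}.\]
\end{lem}
\begin{proof}
Since $2\cos\theta-2+\theta^2\geq0$, the value of $\cD$ on $s\mapsto e^{i\zeta s}$ is a fixed positive multiple of $|\zeta|^k$. Up to a positive constant, the left side is therefore the absolutely convergent integral
\[\int_0^\infty\!\!\int_\R t^k|\zeta|^ke^{-b^2/t^2-t^2\zeta^2/4}e^{-ia\zeta}\,d\zeta\,\frac{dt}t.\]
Substitute $t=w/|\zeta|$ and integrate in $\zeta$. The result is a positive multiple of
\[b^{-1}\int_0^\infty w^{k+1}e^{-w^2(1+a^2/b^2)/4}\,\frac{dw}w,\]
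which has the stated value.
\end{proof}

Assume for the rest of this section that $X$ does not vanish. Put $r_j=25NR_j$ and
\[\Theta(x,r)=r^{-2}\nu(B(x,r)).\]

\begin{lem}\label{level}
There are $c_0,C_0>0$, depending only on $N$, such that for all sufficiently large $j$, all $x\in\cM$ and all unit vectors $e\in E_x$,
\[\cD V_j(x,e)\geq c_0\frac{\Theta(x,r_{j+1})}{\Theta(x,r_j)}-C_0\log K.\]
\end{lem}
\begin{proof}
In this proof $c$ and $C$ depend only on $N$. Move $x$ to the origin and rescale lengths by $1/R_j$. This absorbs the factor $R_j^k$ in $V_j$.

The sum of the $\hat w_z$ has $C^4$ norm at most $C$, so it contributes $O(1)$. If $|z|\geq3N$, then $w_z$ is nonnegative and vanishes near $0$, so $\cD w_z(0,e)\geq0$. It remains to treat the boundedly many $z$ with $|z|<3N$.

Let $e_0=X(x)/|X(x)|$ and $\Sigma=\cM\cap e_0^\perp\cap B(0,6N)$. Rescale time so that the speed at $0$ is one. Since $X$ is Lipschitz, the orbit of $y\in\Sigma$ is $y+\varsigma e_0+o(1)$ for $|\varsigma|<6N$, uniformly as $j\to\infty$. For large $j$ these arcs form a flow box that contains $\cM\cap B(0,5N)$ and lies in $B(0,9N)$, where $\hat\psi_z=1$. By invariance, $\nu$ is a product $\nu^\perp\otimes d\varsigma$ on the box, and $\nu^\perp(\Sigma)\leq m_z$. Up to an error which is $o(1)$ in $C^4$, we thus have
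\[w_z=\frac2{m_z}\int_\Sigma\Gamma_y\,d\nu^\perp(y),\qquad\Gamma_y(x')=\psi_z(x')\int_\R\psi_z(y+\varsigma e_0)G(x'-y-\varsigma e_0)\,d\varsigma.\]
Both $e$ and $y$ are orthogonal to $e_0$. Integrating in $\varsigma$ gives
\[\Gamma_y(se)=\sqrt\pi\int_0^1t^{k-1}e^{-(|se-y|^2+K^{-2})/t^2}\,\psi_z(se)\big(\psi_z(y)+O(t)\big)\frac{dt}t,\]
where the term $O(t)$ does not depend on $s$.

Replace $\psi_z(se)(\psi_z(y)+O(t))$ by $\psi_z(y)^2$. The difference is $O(t+|se-y|)$ and has bounded derivatives. So the resulting error in the integrand has $l$-th derivative at most $Ct^{k-l}e^{-1/(Kt)^2}$ for $l\leq4$. By \eqref{Delta}, its total contribution to $\cD\Gamma_y$ is at most
\[C\int_0^1e^{-1/(Kt)^2}\frac{dt}t\leq C\log K.\]
After applying $\cD$, extending the remaining integral to $t\in(0,\infty)$ changes it by at most $C\int_1^\infty t^{-2}dt$. Lemma \ref{student}, with $a=y\cdot e$ and $a^2+b^2=|y|^2+K^{-2}$, now gives
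\[\cD\Gamma_y(0,e)\geq\frac{c\,\psi_z(y)^2K^{-k}}{(|y|^2+K^{-2})^{(k+1)/2}}-C\log K.\]

We keep the first term only for the lattice point $z$ nearest to $0$ and for $|y|<50N/K$. There it is at least $cK$. In the original units, $m_z\leq\nu(B(x,r_j))$, and
\[\nu(B(x,r_{j+1}))\leq CK^{-1}\nu^\perp(B(x,2r_{j+1})).\]
The retained contribution is thus at least $cK^2\nu(B(x,r_{j+1}))/\nu(B(x,r_j))$, as claimed.
\end{proof}

We now fix $K\geq100$ so that
\begin{equation}\label{K}
c_0K^{0.01}\geq4C_0\log K.
\end{equation}

\begin{defn}
A point $x\in\cM$ is $r$-thick if $\Theta(x,r)\geq r^{-0.01}\Theta(x,r^{0.21})$.
\end{defn}

\begin{lem}\label{sign}
Let $x\in\cM$, let $e\in E_x$ be a unit vector, and let $0<a<b\leq1$. Then
\[\int_a^b\Delta_sV(x,e)\frac{ds}{s^{1+k}}\leq C+C\log\frac ba.\]
If $r$ is small, $x$ is $r$-thick, $[r,r^{0.21}]\subset[a,b]$ and $b/a\leq1/r$, then this integral is at most $-c\log(1/r)$.
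\end{lem}
\begin{proof}
By \eqref{der} and \eqref{Delta}, each $v_i$ contributes $O(i^{-2})$. The term $V_j$ contributes $O((b/R_j)^{4-k})$ if $R_j>b$, and $O((R_j/a)^{k-2})$ if $R_j<a$. For the other $j$, replacing $[a,b]$ by $(0,\infty)$ makes an error $O((a/R_j)^{4-k}+(R_j/b)^{k-2})$. All these errors have a bounded sum. So the integral equals
\[-\ep\sum_{a\leq R_j\leq b}\cD V_j(x,e)+O(1),\]
and the first claim follows from Lemma \ref{level}.

For the second, choose $j_1,j_2$ with $r_{j_1}\leq r^{0.21}<Kr_{j_1}$ and $r\leq R_{j_2}<Kr$. Then
\[J:=j_2-j_1=0.79\,\frac{\log(1/r)}{\log K}+O(1).\]
The product of the ratios $\Theta(x,r_{j+1})/\Theta(x,r_j)$ over $j_1\leq j<j_2$ is at least $cr^{-0.01}$. By the inequality of arithmetic and geometric means, their sum is at least $JK^{0.01}$ for small $r$. The whole sum above has at most $2J$ terms. By Lemma \ref{level} and \eqref{K}, it is at least $2JC_0\log K-C$.
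\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{Sec4}

Throughout this section we suppose that $\tilde\nu$ is not carried by a closed orbit. Since $\tilde\nu$ is the only Mather measure, the flow on $\cM$ is uniquely ergodic and minimal. It has no fixed or periodic point, so all results of Sections \ref{Sec2} and \ref{Sec3} apply.

Define the \emph{closing exponent} $\beta_*\in[0,\infty]$ as the supremum of those $\beta$ for which there are loops of arbitrarily large period $T$ with action at most $T^{-\beta}$. We exclude in turn the cases $\beta_*<3$, $3\leq\beta_*<\infty$ and $\beta_*=\infty$.

If $\beta>\beta_*$, then \eqref{aper} and Lemma \ref{basic} (1) give, for small $r$,
\begin{equation}\label{girth}
|x_t-x|\leq r\quad\Longrightarrow\quad|t|\leq Cr\ \text{ or }\ |t|\geq cr^{-2/\beta}.
\end{equation}

\subsection{Two lemmas on nearby orbits}

\begin{lem}\label{contr}
Let $r$ be small and $x,y\in\cM$. Suppose that, for all $|t|\leq r^{-0.62}$, the point $x_t$ is $r$-thick and the displacement $\xi$ of $y$ from $x$ satisfies $|\xi(t)|\leq r^2$. Then
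\[|\xi(0)|\leq\exp(-r^{-0.005})\max_{|t|\leq r^{-0.62}}|\xi(t)|.\]
\end{lem}
\begin{proof}
Let $\eta$ be a compactly supported field with $\omega:=|\eta|+|\dot\eta|\leq1$. For $|s|$ at most a small constant $s_1$, put $f_t(s)=F(t,s\eta,s\dot\eta,sb_1)$. Then $f_t''(0)=q(\eta)$, and $\int(f_t(s)-f_t(0))\,dt\geq0$ because actions are nonnegative. We claim that
\[\Delta_sf_t=\Delta_sV(x_t,\eta)+O(s^4\omega^4).\]
The part of $f_t$ coming from $L+c(V)$ is $C^4$, so it contributes only to the error. Write $\Pi(x_t+s\eta)=x_t+s\eta+s^2\zeta(s)$ with $\zeta$ smooth. The remaining part of $f_t$ is
\[V(x_t+s\eta)+s^2h_2(s)+sh_3(s),\]
where $h_2(s)=\int_0^1DV(x_t+s\eta+\theta s^2\zeta)\zeta\,d\theta$ and $h_3(s)=b_1V(\Pi(x_t+s\eta))$. Since $V\in C^3$, both $|h_2''|$ and $|h_3'''|$ are at most $C\omega^4$. The claim follows from Taylor's formula. Integrating against $s^{-1-k}ds$, we obtain
\begin{equation}\label{levy}
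0\leq Cr^{2-k}Q(\eta)+\int|\eta|^k\int_{r|\eta|}^{s_1|\eta|}\Delta_sV\Big(x_t,\frac\eta{|\eta|}\Big)\frac{ds}{s^{1+k}}\,dt+C\int\omega^4\,dt.
\end{equation}

We may assume that $\xi\not\equiv0$. Let $\ell=r^{-0.61}$ and $\Sigma_m=\int_{-m\ell}^{m\ell}|\xi|^kdt$. Suppose that $\Sigma_{m+1}\leq2\Sigma_m$ for some integer $m$ with $1\leq m\leq r^{-0.01}-1$. Let $\chi$ be the piecewise linear cutoff equal to $1$ for $|t|\leq m\ell$ and to $0$ for $|t|\geq(m+1)\ell$. Take $\eta=c\,\Sigma_{m+1}^{-1/k}\chi\xi$. Since $|\dot\xi|\leq C|\xi|$, for a suitable $c$ we have
\[\omega\leq1,\qquad\int\omega^4\,dt\leq C,\qquad\int|\eta|^k\,dt\geq c.\]
By \eqref{cacc} and H\"older's inequality,
\[Q(\eta)\leq C\ell^{-1-2/k}+Cr^{2-0.62}\leq Cr^{1.01}.\]
So the first term of \eqref{levy} tends to $0$ with $r$.

We apply Lemma \ref{sign} to the second term. At times with $s_1|\eta|\geq r^{0.21}$, the inner integral is at most $-c\log(1/r)$. At the other times it is at most $C\log(1/r)$, and these times contribute at most $Cr^{0.63-0.62}$ to $\int|\eta|^kdt$. Thus \eqref{levy} gives $0\leq C-c\log(1/r)$, which is false for small $r$.

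Hence $\Sigma_{m+1}>2\Sigma_m$ for all such $m$. Since $|\xi(0)|^k\leq C\Sigma_1$, the lemma follows.
\end{proof}

\begin{lem}\label{cells}
Assume $\beta_*<\infty$. There is $p>0$ with the following property. As $\rho\to0$, a subset of $\cM$ of measure $1-o(1)$ can be split into at most $\rho^{-p}$ Borel cells, such that any $x,y$ in the same cell satisfy $|x_t-y_t|\leq\rho$ for $|t|\leq1/\rho$.
\end{lem}
\begin{proof}
Fix $\beta>\max\{\beta_*,3\}$. Put $\ell=1/\rho$, $s=\rho^\beta$ and $\omega=s^{2n+8}$. Take an $s$-net $\{z_a\}$ of $M$ with at most $Cs^{-n}$ points. Let $f_a$ be an $s$-bump over $B(z_a,2s)$, and let $\bar f_a=s^2(f_a-\nu(f_a))$.

By \eqref{S2}, $\int(\sL+\omega\bar f_a)\,d\tilde\mu\geq-C_1\omega^2$ for every closed $\tilde\mu$. So $\sL+\omega\bar f_a$ has a subsolution $u_a$ at level $C_1\omega^2$, and these functions are equi-Lipschitz. Consequently
\[D_a(x)=\int_{-2\ell}^{2\ell}\big(\omega\bar f_a(x_t)+C_1\omega^2\big)dt-\big[(u_a-u)(x_t)\big]_{-2\ell}^{2\ell}\]
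is nonnegative. Its mean is $4C_1\omega^2\ell$. Outside a set of measure at most $Cs^{-n}\omega^{1/2}\ell=o(1)$, all the $D_a$ are at most $\omega^{3/2}$. Split the remaining points according to the grid cubes of side $\omega^{3/2}$ containing $x_{-2\ell}$, $x$ and $x_{2\ell}$. The number of cells is polynomial in $1/\rho$.

For $x,y$ in one cell,
\[\Big|\int_{-2\ell}^{2\ell}\big(f_a(x_t)-f_a(y_t)\big)dt\Big|\leq Cs^{-2}\omega^{1/2}=o(s).\]
An orbit that comes within $s$ of $z_a$ stays in $B(z_a,2s)$ for a time at least $cs$. So for each integer $t$ with $|t|\leq\ell+1$ there is $\theta_t\in[-2\ell,2\ell]$ with $|y_t-x_{\theta_t}|\leq Cs$, and we can take $\theta_0=0$. The points $x_{\theta_t+1}$ and $x_{\theta_{t+1}}$ are $Cs$-close. Since $s^{-2/\beta}=\ell^2$, \eqref{girth} gives $|\theta_{t+1}-\theta_t-1|\leq Cs$. Therefore $|x_t-y_t|\leq Cs\ell\leq\rho$ for $|t|\leq\ell$.
\end{proof}

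\subsection{The closing exponent is at least three}

\begin{lem}\label{trace}
If $\beta_*<3$, then $\int\|g_\tau^{-1}\|\,d\nu\leq C\tau^{1.503}$ for large $\tau$.
\end{lem}
\begin{proof}
Let $r=c\tau^{-3/2}$, with $c$ small. By \eqref{girth}, two points of an orbit arc of duration $4\tau$ can then be $Cr$-close only if their times differ by $O(r)$.

\medskip

\noindent{\bf Step 1.} Let $f$ be smooth, with $\nu(f)=0$ and $\|f\|_\infty+r^2\|D^2f\|_\infty\leq C$. For $x\in\cM$, consider the Hilbert space of fields on $[0,3\tau]$ vanishing at both ends, with norm $Q^{1/2}$. On it define the functional
\[\Lambda_{f,x}(\eta)=\int_0^{3\tau}\big(Df(x_t)\eta+f(x_t)b_1(\eta,\dot\eta)\big)dt.\]
Its Riesz representative $\eta_x$ depends continuously on $x$ and is bounded in $C^1$ for fixed $f$ and $\tau$. Put $\Lambda=\int\|\Lambda_{f,x}\|^2d\nu(x)$.

Average the occupation measures of the curves $\gamma_{s\eta_x}$ with respect to $\nu$, and normalize. The resulting measure $\tilde\mu^s$ is closed, because both endpoints have law $\nu$. As $s\to0$,
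\[\A(\tilde\mu^s)=\frac{s^2\Lambda}{6\tau}+O(s^3),\qquad\mu^s(f)=\frac{s\Lambda}{3\tau}+O(s^2).\]
Hence \eqref{S2} gives
\begin{equation}\label{susc}
\int\|\Lambda_{f,x}\|^2\,d\nu(x)\leq C\tau r^{-\kappa}.
\end{equation}

\medskip

\noindent{\bf Step 2.} Fix a small constant $h>0$. Choose points $z_1,z_2,\dots$ of $\cM$ successively, each at distance more than $hr$ from the arcs $\phi_{[-h,h]}z_i$ of the earlier ones, until no choice is left. For $1\leq l\leq N$ put
\[f_{il}(z)=\frac1r\int_{-h}^h\varphi_{il}\Big(\frac{z-\phi_sz_i}r\Big)ds,\qquad\varphi_{il}(w)=(w_l-a_{il})\varphi(w),\]
where $a_{il}\in[-1,1]$ is chosen so that $\nu(f_{il})=0$. We have $\|D^mf_{il}\|_\infty\leq Cr^{-m}$ for $m\leq2$.

The supports of these functions have bounded overlap. Indeed, if too many points $\phi_{s_i}z_i$ with $|s_i|\leq h$ lay in one $r$-ball, two of them would be $chr$-close with $|s_i-s_j|\leq h$, contrary to the choice of the $z_i$. So \eqref{susc} applies to $\sum\pm f_{il}$ for every choice of signs. Averaging over the signs,
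\begin{equation}\label{susc2}
\int\sum_{i,l}\|\Lambda_{f_{il},x}\|^2\,d\nu(x)\leq C\tau r^{-\kappa}.
\end{equation}

\medskip

\noindent{\bf Step 3.} Let $t\in[\tau,2\tau]$ be an integer, and let $v$ be a unit eigenvector for the least eigenvalue of $g_\tau(x_t)$. Let $\eta$ minimize $Q$ among the fields supported in $[t-\tau,t+\tau]$ with $\eta(t)=v$. Then $Q(\eta)=1/\|g_\tau^{-1}(x_t)\|$, and $|\eta|+|\dot\eta|\leq C$ on $[t-1,t+1]$.

Choose $i$ such that $x_t$ is within $hr$ of $\phi_{[-h,h]}z_i$, and $l$ such that $|v_l|\geq N^{-1/2}$. By the choice of $r$, the orbit arc meets each ball $B(\phi_sz_i,r)$ only during one time interval of length $O(r)$, at distance $O(h)$ from $t$. There we have $\eta=v+O(h)$, and the argument of $\varphi_{il}$ is $\varsigma X(x_t)+O(h)$, where $\varsigma$ is time rescaled by $1/r$. Since $\varphi$ is radial and $v\perp X(x_t)$,
\[\Lambda_{f_{il},x}(\eta)=\frac{2h}r\Big(v_l\int_\R\varphi(\varsigma X(x_t))\,d\varsigma+O(h)\Big)+O(1).\]
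If $h$ is small enough, this gives $\|\Lambda_{f_{il},x}\|^2\geq cr^{-2}\|g_\tau^{-1}(x_t)\|$. Different integers $t$ give different indices $i$, again by the choice of $r$. Summing over $t$ and using \eqref{susc2}, we get
\[\int\|g_\tau^{-1}\|\,d\nu\leq Cr^{2-\kappa}=C\tau^{1.503}.\qedhere\]
\end{proof}

\begin{lem}\label{rate}
If $\beta_*<3$, then $\int\|g_\tau-g\|\,d\nu\leq C\tau^{-1}\log\tau$ for large $\tau$.
\end{lem}
\begin{proof}
For $\tau\leq t\leq9\tau$ put
\[d(t)=\int\log\det\big(S^t_+-S^{10\tau-t}_-\big)d\nu,\qquad m(t)=\int\tr\sA^{-1}\big(S^t_++S^{10\tau-t}_--2\sB\big)d\nu.\]
We have $g_{9\tau}\leq S^t_+-S^{10\tau-t}_-\leq C$. So Lemma \ref{trace} and Jensen's inequality give $|d|\leq C\log\tau$. By \eqref{det} and the invariance of $\nu$, we have $d'=-m$. The function $m$ is nonincreasing. Integrating it over $[\tau,2\tau]$ and over $[8\tau,9\tau]$, we obtain
\[\int\tr\sA^{-1}(g_{2\tau}-g_{8\tau})\,d\nu=m(2\tau)-m(8\tau)\leq C\tau^{-1}\log\tau.\]
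Since $g_{2\tau}\geq g_{8\tau}$, the lemma follows by summing over a geometric sequence of values of $\tau$.
\end{proof}

The next lemma shows that a displacement in the kernel of $g$ can be closed at much less than the quadratic cost. Write $v=v^0+v^1$ with $v^0\in\ker g(x)$ and $v^1\perp\ker g(x)$, and put
\[\Phi(x,v)=4U(x,v)-(S_+(x)+S_-(x))v\cdot v.\]

\begin{lem}\label{cheap}
Assume $\beta_*<3$. Let $r$ be small and $\tau=r^{-0.28}$. There is $\mathcal R\subset\cM$ with $\nu(\mathcal R)\geq0.98$ such that, for $x\in\mathcal R$ and $v\in E_x$ with $|v|\leq r^{0.999}$:
\begin{itemize}
\item[(1)] $|g(x)v|\geq c|v^1|$ and $|\Phi(x,v)|\leq C(|v^1|^2+r^{2.27})$;
\item[(2)] there is a curve from $\Pi(x+v)$ to $x_\tau$, of duration at most $2\tau$ and speed at most $1+\max|X|$, whose action is at most $C(|v^1|^2+r^{2.27})$.
\end{itemize}
\end{lem}
\begin{proof}
Choose $c>0$ such that, on a set of measure $0.99$, all nonzero eigenvalues of $g$ are at least $c$. Let $\mathcal R$ consist of the points of this set with
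\[\|g_\tau(x)-g(x)\|\leq r^{0.275},\qquad\int_{-\tau}^\tau\|g_{2\tau}^{-1}(x_t)\|\,dt\leq r^{-0.71}.\]
By Lemmas \ref{trace} and \ref{rate}, these two conditions fail on a set of measure $o(1)$.

Let $\eta^0$ minimize $Q$ among the fields supported in $[-\tau,\tau]$ with $\eta^0(0)=v^0$. Then $Q(\eta^0)=g_\tau v^0\cdot v^0\leq r^{2.273}$. By the definition of $g_{2\tau}$,
\[|\eta^0(t)|^2\leq\|g_{2\tau}^{-1}(x_t)\|\,Q(\eta^0),\]
so $\|\eta^0\|_{L^2}^2\leq r^{1.563}$. On each side of $0$, $\eta^0$ is a Jacobi field, and its $C^1$ norm on a unit interval is controlled by its $L^2$ norm there. Hence $|\eta^0|+|\dot\eta^0|$ is small, and the integral of its cube is at most $Cr^{2.34}$.

Take $\eta=\eta^0+(1-|t|)_+v^1$. Integration by parts shows that $\int_{-\tau}^0q(\eta^0,\eta-\eta^0)\,dt=S^\tau_+v^0\cdot v^1$. Since $0\leq S^\tau_+-S_+\leq g_\tau-g$, it follows that
\[\int_{-\tau}^0q(\eta)\,dt=S_+v\cdot v+O(|v^1|^2+r^{2.27}).\]
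The same holds on $[0,\tau]$ with $-S_-$ in place of $S_+$. By \eqref{taylor}, up to an error $O(|v^1|^2+r^{2.27})$, the actions of the two halves of $\gamma_\eta$ are
\[\tfrac12S_+v\cdot v-U(x,v)\quad\text{and}\quad U(x,v)-\tfrac12S_-v\cdot v.\]
Both actions are nonnegative, and these two expressions add up to $\frac12gv\cdot v\leq C|v^1|^2$. So both expressions and both actions are $O(|v^1|^2+r^{2.27})$. This proves (1) and (2).
\end{proof}

\begin{prop}\label{three}
We have $\beta_*\geq3$.
\end{prop}
\begin{proof}
Suppose that $\beta_*<3$. Let $\alpha>0$ be small and let $\ell=\Lambda\log(1/r)$, where the constant $\Lambda$ is chosen in Step 2.

\medskip

\noindent{\bf Step 1.} We show that, for almost every $x$ and all sufficiently small $r$, the following holds: if $y\in\cM$, $|y-x|\leq2r$, and $|y_t-x_t|\leq r^\alpha$ for $|t|\leq r^{-\alpha}$, then
\begin{equation}\label{apriori}
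|\xi(t)|\leq r^{0.999}\quad\text{for }|t|\leq\ell.
\end{equation}
Apply Proposition \ref{lyap} to the Euler--Lagrange flow, with $\omega$ small in terms of $\alpha,\Lambda,\lambda$. Let $z_i$ be the difference of the two lifted orbits at time $i$, read in exponential charts of $TM$. For $0\leq i\leq(\Lambda+2/\lambda)\log(1/r)+2$, the Lyapunov norm is at most $r^{-\alpha/3}$ times the Riemannian norm. So in this range
\[\|z_i\|\leq1,\qquad\|z_{i+1}-DFz_i\|\leq Cr^{2\alpha/3}\|z_i\|.\]
Let $1\leq i\leq\ell$. If $\|z_i\|=\|z_i^u\|$, this equality persists and the norm grows by a factor at least $e^{\lambda/2}$ at each later step. Then $\|z_i\|\leq r$. Otherwise $\|z_i\|=\|z_i^{cs}\|\leq e^{2\omega}\|z_{i-1}\|$. By induction, $\|z_i\|\leq C(x)e^{2\omega\ell}r$. This gives \eqref{apriori} for $t\geq0$. Negative times are treated with the reversed flow.

\medskip

\noindent{\bf Step 2.} Suppose that \eqref{apriori} holds, and that $x_t\in\mathcal R$ for at least half of the times in $[0,\ell]$ and for at least half of those in $[-\ell,0]$. We claim that
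\begin{equation}\label{goodt}
x_t\in\mathcal R\ \text{ and }\ |\xi^1(t)|^2\leq r^{2.27}\quad\text{for some }|t|\leq\ell.
\end{equation}
By \eqref{dU}, and by \eqref{square} applied to $S_+$ and to $S_-$,
\[\frac d{dt}\Phi(x_t,\xi)\geq c|g\xi|^2-C_1r^{2.997}.\]
So $f(t)=\Phi(x_t,\xi(t))+C_1r^{2.997}t$ is nondecreasing, and $|f|\leq Cr^{1.998}$ on $[-\ell,\ell]$. If \eqref{goodt} fails, Lemma \ref{cheap} (1) gives $f'\geq c(|f|+r^{2.27})$ at almost every $t$ with $x_t\in\mathcal R$. If $f(0)\geq0$, this yields $f(\ell)\geq r^{2.27}(e^{c\ell/2}-1)$. If $f(0)\leq0$, it yields the same bound for $-f(-\ell)$. Both are impossible once $c\Lambda\geq2$.

\medskip

\noindent{\bf Step 3.} Let $n(r)/r$ be the least number of balls of radius $r$ whose union has measure at least $\frac12$. Take the cells of Lemma \ref{cells} with $\rho=r^\alpha$. By Markov's inequality, the condition on the times in Step 2 fails on a set of measure at most $0.08$. So, for small $r$, the points that satisfy this condition, satisfy the implication of Step 1, and belong to a cell have measure at least $\frac34$.

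Hence there is a set $Y$ of such points, contained in one cell and in one $r$-ball, with $\nu(Y)\geq r^{1+p\alpha}/4n(r)$. Lemma \ref{basic} (2) gives $x\in Y$ and $y=x_T\in Y$ with
\[2\leq T\leq Cr^{-p\alpha}n(r).\]
By \eqref{girth}, $T\geq cr^{-2/3}$, which is much larger than $\tau=r^{-0.28}$.

Take $t$ as in \eqref{goodt}. Lemma \ref{cheap} (2) gives a curve from $x_{T+\sigma(t)}$ to $x_{t+\tau}$. Completing it by the orbit of $x$, we obtain a loop $P$ with period between $T/2$ and $2T$, and with $\A(P)\leq Cr^{2.27}$. Since $\beta_*<3$,
\[T\geq cr^{-2.27/3},\qquad\A(\tilde\mu_P)\leq Cr^{3.026}.\]

Let $s=r^{1.005}/3$. Then $s^{-\kappa}\A(\tilde\mu_P)\to0$. By \eqref{S1}, the complement of $B(P,2s)$ has measure $o(1)$. The set $B(P,2s)$ is covered by $CT/s$ balls of radius $3s$. We conclude that, for all small $r$,
\[n(r^{1.005})\leq Cr^{-p\alpha}n(r),\qquad n(r)\geq r^{-0.75+p\alpha}.\]
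The number $d=\limsup_{r\to0}\log n(r)/\log(1/r)$ is finite. It satisfies $0.005\,d\leq p\alpha$ and $d\geq0.75-p\alpha$. Since $p$ does not depend on $\alpha$, this is a contradiction for small $\alpha$.
\end{proof}

\subsection{The closing exponent is infinite}

\begin{prop}\label{infinite}
We have $\beta_*=\infty$.
\end{prop}
\begin{proof}
Suppose that $3\leq\beta_*<\infty$. For $\beta\geq3$ we have $(0.78+0.42/\beta)(\beta+1)\geq3.68$. So we can choose $\beta_1<\beta_*<\beta_2$ such that
\[\theta(\beta_1+1)\geq3.65,\quad\text{where }\theta=0.78+0.42/\beta_2.\]
By \eqref{girth}, the part of $\cM$ in a ball of small radius $\rho$ has $c\rho^{-1-2/\beta_2}$ disjoint images under the flow. Its measure is therefore at most $C\rho^{1+2/\beta_2}$. Taking $\rho=r^{0.21}$, we see that
\begin{equation}\label{thin}
\nu(B(x,r))\leq Cr^{1+\theta}\quad\text{if }x\text{ is not }r\text{-thick}.
\end{equation}

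Take a loop $P$ of large period $T$ with $\A(P)\leq T^{-\beta_1}$. For small $s$, and a small constant $c_1$, put
\[Z=\{x\in\cM:\ \nu(B(x,6s))\leq c_1s/T\},\qquad a=s^{-\kappa}T^{-\beta_1-1}+s^{10}.\]
We claim that $\nu(Z)\leq Ca$. Cover $Z$ by the balls $B(z_i,s)$ centered at a maximal $s$-separated subset of $Z$. By \eqref{S1}, the balls for which $B(z_i,3s)$ misses $P$ have a union of measure at most $Ca$. Let $I$ be the number of the other indices. The loop spends a time at least $cs$ in each corresponding ball $B(z_i,4s)$, and these balls have bounded overlap. The second form of \eqref{S1}, applied to their union, gives
\[cIs/T\leq C(c_1Is/T+a).\]
If $c_1$ is small, then $Is/T\leq Ca$, and the claim follows.

Define $r$ by $r^\theta=c_2/T$, and let $s=c_3r$. Choose first $c_3$ and then $c_2$ small. By \eqref{thin} and the invariance of $\nu$, if $x$ is not $r$-thick then $x_t\in Z$ for all $|t|\leq1$. Also $\nu(Z)\leq Cr^{3.65-\kappa}$. Hence, outside a set of measure at most $Cr^{0.648-0.62}$, the point $x_t$ is $r$-thick for all $|t|\leq r^{-0.62}$.

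Use Lemma \ref{cells} with $\rho=r^3$. Some cell contains a set of such points of measure at least $r^{3p}/2$. By Poincar\'e recurrence, this set contains points $x$ and $y=x_{T'}$ with $2\leq T'\leq Cr^{-3p}$. Lemma \ref{contr} gives
\[|x_{T'+\sigma(0)}-x|\leq\exp(-r^{-0.005}).\]
This contradicts \eqref{girth} when $T$ is large.
\end{proof}

\begin{lem}\label{hyp}
There are $\rho_0,\lambda>0$ such that the following hold.
\begin{itemize}
\item[(1)] If the displacement of $y\in\cM$ from $x\in\cM$ satisfies $|\xi|\leq\rho_0$ on $[-\ell,\ell]$, then $|\xi(0)|\leq Ce^{-\lambda\ell}$.
\item[(2)] As $\delta\to0$, there is a family of $\delta^{-o(1)}$ balls of radius $\delta$ such that every orbit arc in $\cM$ of duration $2$ meets one of them.
\end{itemize}
\end{lem}
\begin{proof}
Let $m\geq10$. By Proposition \ref{infinite}, there is a loop $P$ of arbitrarily large period $T$ with $\A(P)\leq r^{50}$, where $r=T^{-m}$. Let $s=r^3$. By \eqref{S1},
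\begin{equation}\label{outside}
\nu(M\setminus B(P,2s))\leq Cs^{10}.
\end{equation}

We first show that $\cM\subset B(P,4r)$. For $x\in\cM$, let $t_\pm$ be the least $t\geq2$ with $\dist(x_{\pm t},P)\leq4s$. These times exist by minimality. Using Lemma \ref{basic} (1), join the two ends of this orbit arc to $P$, and close up along $P$. We obtain a loop $P'$ through $x$, of some period $T'$, with $\A(P')\leq Cs^2$. It spends a time at least $T'-T-4$ outside $B(P,4s)$. The second form of \eqref{S1} and \eqref{outside} give
\[T'-T-4\leq C(s^{10}T'+s^{2-\kappa}),\]
so $T'\leq Cr^{-3.006}$. If $\dist(x,P)\geq4r$, the same two estimates, applied to $B(x,r)$ at scale $r$, give
\[cr/T'\leq C(r^{10}+r^{6-\kappa}/T').\]
This is impossible for small $r$.

Thus $\mu_P(B(x,5r))\geq cr/T$ for every $x\in\cM$, and \eqref{S1} yields
\begin{equation}\label{mass}
\nu(B(x,7r))\geq cr/T\quad\text{for every }x\in\cM.
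\end{equation}
In particular $\Theta(x,7r)\geq cr^{-0.9}$, while $\Theta(x,(7r)^{0.21})\leq r^{-0.42}$. So every point of $\cM$ is $7r$-thick. Fix one such small $r$. By Lemma \ref{contr}, a displacement bounded by $\rho_0=(7r)^2$ is, at each time, at most half of its maximum over a centered interval of fixed length. Iteration gives (1).

Fix a small $\rho_1>0$ such that $|x_t-y_t|\leq\rho_1$ on an interval implies $|\xi(t)|\leq\rho_0$ and $|\sigma(t)-t|\leq1$ there. Let $N(\ell)$ be the least number of sets of diameter at most $\rho_1$, for the metric $\max_{0\leq t\leq\ell}|x_t-y_t|$, that cover $\cM$.

Now let $m$ and $T$ be large again, and take $\ell=c\log(1/r)$ with $c$ small and independent of $m$. A ball of radius $\rho_1/4$ about $x$ for this metric contains $c/r$ disjoint images of $B(x,7r)\cap\cM$ under the flow. By \eqref{mass} its measure is at least $c/T$. So $N(\ell)\leq CT=Ce^{\ell/cm}$. Since $N$ is submultiplicative and $m$ is arbitrary, $N(\ell)=e^{o(\ell)}$ as $\ell\to\infty$. Applying (1) to the middle points of the arcs of duration $\ell=C\log(1/\delta)$ gives (2).
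\end{proof}

\subsection{Counting pseudo-orbits}
A \emph{$\delta$-pseudo-orbit} is a piecewise continuous map $\gamma$ into $\cM$ with $|\gamma(t+h)-\phi_h\gamma(t)|\leq\delta$ for $0\leq h\leq1$. A \emph{$\delta$-cycle} is a periodic $\delta$-pseudo-orbit of period at least $1$. Let $T(\delta)$ be the infimum of the periods of $\delta$-cycles.

By Lemma \ref{basic} (1), a $\delta$-cycle $\gamma$ of period $T$ is $C\delta$-close to a loop of the same period and of action at most $CT\delta^2$. So \eqref{S2} gives
\begin{equation}\label{cyc}
\Big|\frac1T\int_0^Tf(\gamma(t))\,dt-\nu(f)\Big|\leq C\delta^{0.02}\quad\text{for every }\delta^{0.65}\text{-bump }f.
\end{equation}
The same bound holds for $C\delta$-cycles.

\medskip

\noindent{\bf Proof of Theorem \ref{thm2}.} We derive incompatible lower and upper bounds for $T(\delta)$. Let $\delta$ be small and $r=\delta^{0.65}$. Let $P$ be a $\delta$-cycle of period $T\leq1.01\,T(\delta)$. We keep the constant $\rho_1$ from the last proof.

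\medskip

\noindent{\bf Step 1.} We show that $T\leq\delta^{-o(1)}$ and that, for some constant $C_1$,
\begin{equation}\label{near}
\dist(x,P)\leq Cr,\qquad\nu(B(x,C_1r))\geq cr/T\quad\text{for all }x\in\cM.
\end{equation}
Follow the orbit of $x$ until it returns $\delta$-close to $x$ at a large time. In each interval $[3i-1,3i+1]$ lying at distance at least $1$ from both ends, mark a visit to a ball of Lemma \ref{hyp} (2). As long as one ball is marked twice, delete the arc between the two marks. This produces a $C\delta$-cycle of period $\delta^{-o(1)}$ containing $\phi_{[0,1]}x$. In particular $T\leq\delta^{-o(1)}$.

Apply \eqref{cyc} to this cycle and to $P$, with an $r$-bump over $\phi_{[0,1]}x$. It follows that $P$ comes within $r$ of this arc. So $P$ passes within $Cr$ of $x$, and follows the arc within $Cr$ for a unit of time. By \eqref{cyc} again, a $Cr$-neighborhood of the arc has measure at least $1/2T$. Its intersection with $\cM$ is covered by $C/r$ images of $B(x,C_1r)\cap\cM$ under the flow. This proves \eqref{near}.

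\medskip

\noindent{\bf Step 2.} We show that
\begin{equation}\label{double}
T(\delta^{0.6})\leq0.51\,T(\delta).
\end{equation}
Suppose that $|P(a)-P(b)|\leq\delta^{0.61}$ for some $a,b$ at distance at least $1$ in $\R/T\Z$. Then the shorter arc of $P$ between $a$ and $b$ is a $\delta^{0.6}$-cycle, and \eqref{double} holds.

Suppose that there are no such $a,b$. By \eqref{near}, any $x,y\in\cM$ with $|x-y|\leq\delta^{0.62}$ are $Cr$-close to points $P(a),P(b)$ with $|a-b|<1$. By \eqref{aper}, $b-a$ is small. Moreover $|y-x_{b-a}|\leq Cr$. So a displacement of size at most $\delta^{0.62}/2$ is in fact at most $Cr$.

Now take a return $y=x_t$ with $t\geq1$ and $|y-x|\leq r$. By continuity, its displacement from $x$ stays below $Cr$ for all time. By Lemma \ref{hyp} (1) it vanishes. Then $x$ is periodic, contrary to our assumption. This proves \eqref{double}.

Since $\log(1/0.51)/\log(1/0.6)>1.3$, iterating \eqref{double} gives
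\begin{equation}\label{lower}
T(\delta)\geq c\,(\log(1/\delta))^{1.3}.
\end{equation}

\medskip

\noindent{\bf Step 3.} Let $\ell=\Lambda\log(1/\delta)$, with $\Lambda$ a large constant. We show that, for every $z\in\cM$, there are $z^+,z^-\in\cM\cap B(z,C_1r)$ whose orbits are more than $\rho_1$ apart at some time in $[0,\ell]$.

By \eqref{near} and Lemma \ref{basic} (2), this ball contains points $x$ and $x_{T'}$ with $2\leq T'\leq CT$. If their orbits stay $\rho_1$-close on $[0,\ell]$, Lemma \ref{hyp} (1), applied at time $\ell/2$, gives a $Ce^{-\lambda\ell/2}$-cycle of period at most $T'+1$. Then
\[T(\delta^{\lambda\Lambda/3})\leq CT(\delta),\]
with $C$ independent of $\Lambda$. For large $\Lambda$ this contradicts \eqref{double}.

\medskip

\noindent{\bf Step 4.} Start at $z=P(0)$, jump to $z^+$ or $z^-$, and follow the flow for time $\ell$. Repeat from the point reached, $J$ times in all. This gives $2^J$ different $Cr$-pseudo-orbits on $[0,J\ell]$. Any two of them are more than $\rho_1$ apart at some time. Each ends within $Cr$ of a point $P(a)$ with $0\leq a<T$.

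Choose $J\leq C\log T$ with $2^J>4T+1$. Then two of these pseudo-orbits, $\gamma$ and $\gamma'$, have parameters with $|a-a'|\leq\frac14$. Complete them to $Cr$-cycles by the arcs $P|_{[a,2T]}$ and $P|_{[a',2T]}$. Both periods are $\delta^{-o(1)}$. Let $s=r^{0.65}$. Applying \eqref{cyc} to both cycles, with $r$ in place of $\delta$, we get
\[\Big|\int_0^{J\ell}\big(f(\gamma(t))-f(\gamma'(t))\big)dt\Big|\leq\frac14+o(1)\quad\text{for every }s\text{-bump }f.\]
Take for $f$ a bump over an arc of $\gamma'$ of duration $1$. It follows that $\gamma$ comes within $s$ of every such arc. Extend $\gamma$ beyond its ends by true orbits. Then for each $t\in[0,J\ell]$ there is $\theta_t\in[-1,J\ell+1]$ with $|\gamma'(t)-\gamma(\theta_t)|\leq Cs$, and we can take $\theta_0=0$.

For $0\leq h\leq1$, the points $\gamma(\theta_t+h)$ and $\gamma(\theta_{t+h})$ are $Cs$-close. If their parameters always differed by less than $1$, they would differ by at most $Cs$, by \eqref{aper}. Then $|\gamma-\gamma'|\leq CsJ\ell<\rho_1$ throughout, which is false. So for some $t$ and $h$ the parameters differ by at least $1$, and $\gamma$ contains a $Cs$-cycle of period at most $J\ell+3$. Since $Cs\leq\delta^{0.4}$,
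\[T(\delta^{0.4})\leq C\log(1/\delta)\log T(\delta).\]
Inserting $T(\delta)\leq1/\delta$ gives $T(\delta)\leq C(\log(1/\delta))^2$. Inserting this bound in turn gives
\[T(\delta)\leq C\log(1/\delta)\log\log(1/\delta).\]
This contradicts \eqref{lower}. Hence $\tilde\nu$ is carried by a closed orbit.\qed

\section{Proof of Theorem \ref{thm1}}\label{Sec5}

The passage from a minimizing closed orbit to a hyperbolic Aubry set is due to Contreras and Iturriaga \cite{CI}. We include the argument because our potentials are only $C^3$.

\medskip

\noindent{\bf Step 1. Density.} Smooth potentials are dense in $C^3(M)$ and can be absorbed into $L$. So it suffices to approximate the zero potential. By Proposition \ref{pen} and Theorem \ref{thm2}, there is $V$ with $\|V\|_{C^3}\leq C\ep$ whose Mather measure is carried by a closed orbit. By the graph property, the projection $\Gamma$ of this orbit is a point or an embedded $C^3$ circle. Using charts that straighten $\Gamma$ and a partition of unity, choose $V_0\in C^3(M)$ comparable to $\dist(\cdot,\Gamma)^2$.

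The orbit remains minimizing for $L+V+\ep V_0$, and the critical value does not change. The subsolution $u$ becomes strict outside $\Gamma$. By Proposition \ref{wkam}, the new Aubry set is exactly this orbit.

Suppose that the orbit is periodic. Its new second variation satisfies $Q(\eta)\geq c\int|\eta|^2dt$ for all compactly supported fields. If the orbit had a multiplier of modulus one within its energy level, there would be a nonzero bounded Jacobi field $\eta$. For a cutoff $\chi$ equal to $1$ on $[-\tau,\tau]$ and with slopes $\pm1/\tau$, we would have
\[c\int_{-\tau}^\tau|\eta|^2dt\leq Q(\chi\eta)=\int\dot\chi^2\,\sA\eta\cdot\eta\,dt\leq C/\tau.\]
This is impossible for large $\tau$. For an equilibrium, the same argument with the usual fixed-time second variation excludes eigenvalues on the imaginary axis. So the closed orbit is hyperbolic.

\medskip

\noindent{\bf Step 2. Openness.} Suppose that the Aubry set of $L+V$ is a single hyperbolic closed orbit. The Mather measure is then unique, so this orbit is also the Ma\~n\'e set. Let $V'$ be close to $V$. By Proposition \ref{wkam} (3), the Aubry set of $L+V'$ lies in a small neighborhood of the orbit. It also lies in the energy level $c(V')$, which is close to $c(V)$. By hyperbolicity, the only nonempty invariant set with these two properties is the continuation of the orbit, and it is again hyperbolic.\qed

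\subsection{Proof of Corollary \ref{cor}}
Take the smooth potentials in the open and dense set of Theorem \ref{thm1}. Bernard \cite{Be2} proved that a smooth Tonelli Hamiltonian has a smooth critical subsolution if its Aubry set is a finite union of hyperbolic closed orbits. This gives (1).

By \cite[Theorems 1.3 and 1.5, Lemma 3.4]{NY}, $u_-$ is locally asymptotically stable, at an exponential rate, if $\partial_uW(x,u_-(x))$ has positive integral against every Mather measure of $H-V+W(x,u_-(x))$. It is unstable if the integral is negative for one such measure. Here this Hamiltonian equals $H-V$, and its only Mather measure is the time average along the closed orbit. This gives (2).\qed

\begin{thebibliography}{99}

\bibitem{Ar} M.-C. Arnaud, \emph{Green bundles, Lyapunov exponents and regularity along the supports of the minimizing measures}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012).

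\bibitem{AMB} S. Aubry, R. S. MacKay and C. Baesens, \emph{Equivalence of uniform hyperbolicity for symplectic twist maps and phonon gap for Frenkel--Kontorova models}, Phys. D 56 (1992).

\bibitem{BCLR} D. Balagu\'e, J. A. Carrillo, T. Laurent and G. Raoul, \emph{Dimensionality of local minimizers of the interaction energy}, Arch. Ration. Mech. Anal. 209 (2013).

\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform Hyperbolicity}, Cambridge University Press, 2007.

\bibitem{Be1} P. Bernard, \emph{Existence of $C^{1,1}$ critical sub-solutions of the Hamilton--Jacobi equation on compact manifolds}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).

\bibitem{Be2} P. Bernard, \emph{Smooth critical sub-solutions of the Hamilton--Jacobi equation}, Math. Res. Lett. 14 (2007).

\bibitem{BQ} X. Bressaud and A. Quas, \emph{Rate of approximation of minimizing measures}, Nonlinearity 20 (2007).

\bibitem{CFP} J. A. Carrillo, A. Figalli and F. S. Patacchini, \emph{Geometry of minimizers for the interaction energy with mildly repulsive potentials}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017).

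\bibitem{Co} G. Contreras, \emph{Proof of the $C^2$ Ma\~n\'e's conjecture on surfaces}, arXiv:2408.01009.

\bibitem{CFR} G. Contreras, A. Figalli and L. Rifford, \emph{Generic hyperbolicity of Aubry sets on surfaces}, Invent. Math. 200 (2015).

\bibitem{CI} G. Contreras and R. Iturriaga, \emph{Convex Hamiltonians without conjugate points}, Ergodic Theory Dynam. Systems 19 (1999).

\bibitem{CIb} G. Contreras and R. Iturriaga, \emph{Global Minimizers of Autonomous Lagrangians}, IMPA, 1999.

\bibitem{CP} G. Contreras and G. P. Paternain, \emph{Connecting orbits between static classes for generic Lagrangian systems}, Topology 41 (2002).

\bibitem{FS} A. Fathi and A. Siconolfi, \emph{Existence of $C^1$ critical subsolutions of the Hamilton--Jacobi equation}, Invent. Math. 155 (2004).

\bibitem{FR} A. Figalli and L. Rifford, \emph{Closing Aubry sets I, II}, Comm. Pure Appl. Math. 68 (2015).

\bibitem{Ma1} R. Ma\~n\'e, \emph{Generic properties and problems of minimizing measures of Lagrangian systems}, Nonlinearity 9 (1996).

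\bibitem{Ma2} R. Ma\~n\'e, \emph{Lagrangian flows: the dynamics of globally minimizing orbits}, Bol. Soc. Brasil. Mat. 28 (1997).

\bibitem{Mat} J. N. Mather, \emph{Action minimizing invariant measures for positive definite Lagrangian systems}, Math. Z. 207 (1991).

\bibitem{NY} P. Ni and J. Yan, \emph{A PDE formulation of Lyapunov stability for contact-type Hamilton--Jacobi equations}, arXiv:2604.24329.

\bibitem{RWY} Y. Ruan, K. Wang and J. Yan, \emph{Lyapunov stability and uniqueness problems for Hamilton--Jacobi equations without monotonicity}, arXiv:2501.08556.

\bibitem{We} F. Wegner, \emph{Bounds on the density of states in disordered systems}, Z. Phys. B 44 (1981).

\bibitem{P1} \emph{$C^2$-generic periodicity and hyperbolicity of Aubry sets}, preprint, arXiv:2612.20702.

\bibitem{P2} \emph{$C^2$-generic Aubry sets for twist maps}, preprint, arXiv:2612.20138.

\end{thebibliography}

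\end{document}
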